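\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sH}{\mathsf{H}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Finite time blow-up for half-wave maps in $n\geq 2$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

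\begin{abstract}
We show that for every $n\geq 2$, half-wave maps from $\R^{n+1}$ into $S^2$ can become singular in finite time, starting from smooth data which are constant outside of a compact set. The singularity is modelled on a smooth self-similar solution in the plane, which we construct in every sufficiently high equivariance class.
\end{abstract}

\maketitle

\section{Introduction}

Write $D=(-\triangle)^{\frac12}$ on $\R^n$, and let $S^2\subset\R^3$ be the unit sphere, with north pole $e_3$. A {\it half-wave map} is a function $u(t,x)\in S^2$, $x\in\R^n$, which solves
\begin{equation}\label{eq:hwm}
u_t=u\times Du.
\end{equation}
The mathematical study of this equation began with \cite{KS}, \cite{LS}. On the line it arises as a continuum limit of spin chains with inverse square interaction \cite{ZS}. It is the first order counterpart of the {\it Schr\"odinger maps equation} $u_t=u\times\triangle u$, and one differentiation in time turns it into the {\it wave maps equation} with additional non-local terms \cite{KS}. It is invariant under $u\mapsto u(\lambda t,\lambda x)$ and conserves the energy
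\[
\int_{\R^n}\big|(-\triangle)^{\frac14}u\big|^2\,dx .
\]
Thus it is energy critical for $n=1$ and {\it energy supercritical} for $n\geq2$.

For $n=1$ the equation is completely integrable. G\'erard and Lenzmann proved global existence for rational data on the line \cite{GL1} and in $H^{\frac12}$ on the circle \cite{GL2}; see Tang and Tian \cite{TT} for $H^{\frac12}$ data on the line. In higher dimensions, global regularity is known for small data. Krieger and Sire \cite{KS} for $n\geq5$, and Kiesenhofer and Krieger \cite{KK} for $n=4$, treated smooth data which are constant outside of a compact set and small in $\dot B^{\frac n2,1}_2$. Smallness in $\dot H^{\frac n2}$ suffices by work of Liu \cite{Liu} ($n\geq 5$) and of Reyes Farina and Schikorra \cite{RS} ($n\geq4$), and Marsden \cite{M} handled $n=3$ with additional angular regularity. Whether large smooth data can blow up is listed as an open question in \cite{L}, and we know of no earlier example in any dimension. For wave maps, Shatah \cite{Sh} obtained singularities by solving an ordinary differential equation and using finite speed of propagation. Neither step is available for \eqref{eq:hwm}. In this paper we answer the question in all supercritical dimensions.

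\begin{thm}\label{thm:Main}
Let $n\geq2$. There are a smooth map $u_0:\R^n\to S^2$, equal to $e_3$ outside of a compact set, and a time $0<T<\infty$, such that the solution $u\in e_3+C([0,T);H^\infty(\R^n))$ of \eqref{eq:hwm} with datum $u_0$ satisfies
\[
C^{-1}(T-t)^{-1}\leq\|\nabla u(t)\|_{L^\infty}\leq C(T-t)^{-1},\qquad 0\leq t<T.
\]
\end{thm}

The singularity comes from an exact self-similar solution in the plane. Let $\cR_\beta$ be the rotation by the angle $\beta$ about $e_3$, and let $(r,\vartheta)$ be the polar coordinates of $y\in\R^2$. A map of the form $Q(y)=\cR_{m\vartheta}\,q(r)$ is called {\it $m$-equivariant}.

\begin{thm}\label{thm:profile}
For every sufficiently large integer $m$ there are numbers $\omega=\frac1\pi\log m+O(1)$ and $b\in(m^{-2.1m},m^{-1.9m})$, and a smooth $m$-equivariant map $Q:\R^2\to S^2$, such that
\begin{equation}\label{eq:profile}
b\,y\cdot\nabla Q+\omega\, e_3\times Q=Q\times DQ .
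\end{equation}
Moreover $Q(0)=-e_3$, $|Q(y)-e_3|\leq\frac1m$ for $|y|\geq2$, and $|\nabla^jQ(y)|\leq C_{j,m}\jb{y}^{-j}$ for all $j$. In particular,
\[
u(t,x)=\cR_{-\frac\omega b\log(T-t)}\,Q\Big(\frac{x}{b(T-t)}\Big)
\]
is a half-wave map which is smooth on all of $\R^2$ for $t<T$ and blows up at time $T$.
\end{thm}

\begin{rem}
Every such $Q$ occurs in Theorem~\ref{thm:Main}. For $n\geq3$ our solution blows up on the sphere $S^{n-2}\times\{0\}$: with $\lambda=b(T-t)$ and any $\sigma\in S^{n-2}$,
\begin{equation}\label{eq:conv}
\cR_{\frac\omega b\log(T-t)}\,u\big(t,(1+\lambda y_1)\sigma,\lambda y_2\big)\longrightarrow Q(y)\quad\text{in }C^1_{loc}(\R^2)\text{ as }t\to T.
\end{equation}
For $n=2$ the same holds for $u(t,\lambda y)$. Thus the smallness conditions in \cite{KS}, \cite{KK}, \cite{Liu}, \cite{RS} cannot be dropped. By rescaling, they also cannot be replaced by smallness of the energy, or of $\|u_0-e_3\|_{H^s}$ with $s<\frac n2$. We make no claim about the stability of the blow-up.
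\end{rem}

The profile is a {\it droplet}: a disc on which $Q\approx-e_3$, separated from the region where $Q\approx e_3$ by a wall of width $\frac1m$. The droplet precesses with a frequency $\omega$ which lies in the continuous spectrum of $D$, and so it radiates. The radiation has to tunnel through the centrifugal barrier $r\lesssim m/\omega$, and leaves with amplitude about $m^{-m}$. It carries off part of the conserved quantity $\int(1-u_3)\,dx$, which forces the droplet to shrink at the speed $b$. There are two main technical obstacles. We must invert the linearisation of \eqref{eq:profile} with no power loss in $b$, although $b\,y\cdot\nabla$ is not a perturbation. We must also prove a {\it lower} bound for the exponentially small radiation; see Lemma~\ref{lem:radiation}.

Several ideas are borrowed from other problems. Self-similar profiles made of a soliton and an exponentially small outgoing wave, with $b$ fixed by a flux balance, are known for the slightly mass supercritical Schr\"odinger equation \cite{MRS}, \cite{BMR}. There the small parameter is in the equation, whereas ours is $\frac1m$. Precessing droplets are classical in ferromagnetism \cite{KIK}, and our use of rearrangements for the wall follows \cite{AB}, \cite{CM}. Placing a lower dimensional singularity on a sphere goes back to \cite{R}; see \cite{Z} for codimension two. The removal of finitely many unstable modes by Brouwer's theorem is as in \cite{CMM}, \cite{MRRS}.

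\section{Technical preliminaries}

We fix a smooth radial cutoff $0\leq\chi\leq1$ which equals $1$ for $|y|\leq1$ and $0$ for $|y|\geq2$. We put $\chi_\rho=\chi(\cdot/\rho)$, $\Lambda=y\cdot\nabla$ and $\Delta_hf=f(\cdot+h)-f$. The norm of $H^k_{ul}$ is $\sup_y\|f\|_{H^k(B(y,1))}$. The dot product is extended bilinearly to $\mathbb C^3$.

\subsection{A semilinear form of the equation}
Recall that $Df(x)=C_n\,\mathrm{p.v.}\!\int (f(x)-f(x'))|x-x'|^{-n-1}dx'$. Set $|f|_*=(\|f\|_{L^\infty}\|\nabla^2f\|_{L^\infty})^{\frac12}$ and
\begin{gather*}
\Gamma(f,g)=D(fg)-fDg-gDf,\\
\Gamma_3(f,g,h)=g\Gamma(f,h)-\Gamma(f,gh)=C_n\int\frac{(f(x)-f(x'))(g(x)-g(x'))}{|x-x'|^{n+1}}\,h(x')\,dx'.
\end{gather*}

\begin{lem}\label{lem:Gamma}
We have $\|Df\|_{L^\infty}\lesssim|f|_*$ and $\|\Gamma(f,g)\|_{L^2}\lesssim|f|_*\|g\|_{L^2}$. If $\|\cdot\|$ is the norm of $L^\infty$ or of $\dot H^k$, $k\geq1$, then $\|\Gamma(f,g)\|\lesssim|f|_*\|g\|+|g|_*\|f\|$.
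\end{lem}

\begin{proof}
Let $f_i$, $g_j$ be the Littlewood-Paley pieces. Then $\sum_i2^i\|f_i\|_{L^\infty}\lesssim|f|_*$, and
\[
\|\Gamma(f_i,g_j)\|_{L^p}\lesssim2^{\min(i,j)}\|f_i\|_{L^\infty}\|g_j\|_{L^p}.
\]
For $|i-j|\leq3$ this holds for each of the three terms of $\Gamma$. Otherwise the multiplier $|\xi+\eta|-|\xi|-|\eta|$ and its rescaled derivatives are $O(2^{\min(i,j)})$, and we expand it in a Fourier series as in \cite{KS}, \cite{KK}. Summing, with almost orthogonality for the low-high terms, gives the lemma.
\end{proof}

Hence $\Gamma$ and $\Gamma_3$ are bounded on $H^k$ and on $H^k_{ul}$ for $k>\frac n2+2$. Like $D$, they are {\it pseudolocal}: the kernel is smooth off the diagonal, so distant regions contribute only through the $L^\infty$ norms of the arguments. We define
\[
T(v)=\tfrac14\Gamma_3\Big(v,v,\frac{\bar v}{1+|v|^2/4}\Big).
\]
If $\|v\|_{L^\infty}\lesssim1$, then
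\begin{equation}\label{eq:tame}
\|T(v)\|_{L^\infty}\lesssim|v|_*,\qquad\|T(v)\|_{\dot H^k}\lesssim|v|_*\|v\|_{\dot H^k}.
\end{equation}

A {\it frame} along a map $U$ into $S^2$ is a field $N=N_1+iN_2$ such that $(N_1,N_2,U)$ is a positively oriented orthonormal basis. For complex valued $v$ we put
\[
\Sigma(v)=\frac{(1-|v|^2/4)U+\Re(\bar vN)}{1+|v|^2/4},\qquad\ell=\sum_{j=0}^2v^jc_j,\qquad(c_0,c_1,c_2)=(N,-U,-\bar N/4).
\]
Thus $v$ is the stereographic coordinate of $\Sigma(v)\in S^2$, centred at $U$. In this coordinate \eqref{eq:hwm} loses no derivatives:

\begin{lem}\label{lem:chart}
Let $u=\Sigma(v)$. The map $a\mapsto\ell\cdot a$ is injective on $T_uS^2$, and $\ell\cdot(u\times a)=i\ell\cdot a$. For any first order derivative $\partial$,
\[
\ell\cdot\partial u=\partial v-\sum_jv^j\,\partial c_j\cdot u,\qquad\ell\cdot Du=Dv+T(v)-\sum_jv^j[D,c_j]\cdot u .
\]
\end{lem}

\begin{proof}
One checks that $\ell\neq0$, $\ell\cdot\ell=\ell\cdot u=0$, $(c_1+2vc_2)\cdot u=-1$ and $c_2\cdot u=-\bar v/(4+|v|^2)$. So $\ell$ is a multiple of a frame at $u$, the orientation being fixed by the case $v=0$. This gives the first two assertions, and the third follows from $\ell\cdot\partial u=-\partial\ell\cdot u$. Finally,
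\[
\ell\cdot Du=-[D,\ell]\cdot u=-\sum_jv^j[D,c_j]\cdot u-[D,v](c_1\cdot u)-[D,v^2](c_2\cdot u),
\]
and $[D,v^2]h=2[D,v](vh)+\Gamma_3(v,v,h)$.
\end{proof}

\subsection{Equivariant functions}
From here until the end of Section~\ref{sec:iteration} we work on $\R^2$, with $m$ large and
\[
k=10,\qquad\eps=\frac1m,\qquad\delta=m^{-m},\qquad x=m\log r\in\R .
\]
Implicit constants and exponents $C$ do not depend on $m$ or $b$, and $o(1)$ refers to $m\to\infty$.

A {\it profile} is a function $v(r)$ together with a type, $0$ or $1$. A profile of type $j$ is identified with $v(r)e^{ijm\vartheta}$. This defines its norms and the action of $D$ on it. Complex conjugation of profiles preserves types, and under multiplication types add modulo $2$. Since $vv'=(ve^{im\vartheta})(v'e^{-im\vartheta})$, and $\vartheta\mapsto-\vartheta$ preserves all our norms, the estimates for products, $\Gamma$ and $\Gamma_3$ remain true for profiles. So does Lemma~\ref{lem:chart}, whose proof is algebraic.

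Let $r_<$, $r_>$ be the smaller and the larger of $r,r'$, and $\varkappa=r_</r_>$. On profiles of type $1$, the kernel of $D$ with respect to $r'dr'$ is, for $r\neq r'$,
\begin{equation}\label{eq:kernel}
-r_>^{-3}\sum_{j\geq0}d_jd_{j+m}\varkappa^{m+2j},\qquad\text{where}\quad\sum_jd_j\varkappa^j=(1-\varkappa)^{-\frac32}.
\end{equation}
It is negative. For $\varkappa\leq\frac12$ it is $O(m^C\varkappa^mr_>^{-3})$, and so are its derivatives in $\log r$.

On profiles of type $j$, the operator $A_j=\eps rD$ commutes with translations in $x$. The classical formula for $D$ on homogeneous functions reads
\[
D(r^pe^{il\vartheta})=a_l(p)\,r^{p-1}e^{il\vartheta},\qquad a_l(p)=2\,\mathsf g\Big(\frac{l+1+p}2\Big)\,\mathsf g\Big(\frac{l-p}2\Big),\qquad-2-l<\Re p<l+1 .
\]
Here $\mathsf g(w)$ is the quotient of the Gamma function at $w+\frac12$ and at $w$, so that $\mathsf g(w)=(w-\frac14)^{\frac12}(1+O(|w|^{-2}))$ for large $w$ with $\Re w\geq0$. The symbol of $A_j$ is $\eps a_{jm}(im\xi)$. Therefore
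\begin{equation}\label{eq:symbols}
A_1(\xi)=\jb\xi+O(\eps),\qquad A_0(\xi)=|\xi|+\eps\,d(m\xi).
\end{equation}
The first formula holds uniformly in each strip $|\Im\xi|\leq\beta<1$. In the second, $\xi$ is real, $d(\tau)=O(|\tau|)$ for $|\tau|\leq1$, and $d(\tau)=-\frac i2\operatorname{sgn}\tau+O(|\tau|^{-1})$ for $|\tau|\geq1$. We write $|\partial|$ and $\jb\partial$ for the operators with symbols $|\xi|$ and $\jb\xi$. Off the diagonal their kernels are $-k_0(x-x')$ and $-k_1(x-x')$, where $k_0,k_1$ are positive and strictly decreasing in $|x|$.

Let $\cH^p$ be the space of type $1$ profiles with norm $\sum_{j\leq k}\|\jb y^p\nabla^jv\|_{L^2(\R^2)}$, and $\cH^\pm=\cH^{\pm5/4}$. On these profiles the operator $(\partial_1+i\partial_2)^l(\partial_1-i\partial_2)^{j-l}$ acts, up to a phase, as $(m/r)^j[(\partial_x-1)^l(\partial_x+1)^{j-l}+O(\eps)]$. These polynomials span all polynomials of degree $\leq j$, so
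\[
\|v\|_{\cH^p}\sim\sum_{j\leq k}m^{j-\frac12}\|\jb r^pr^{1-j}v\|_{H^j(dx)} .
\]
We say that an operator is $O_w(c)$ if its norm on $r^pH^j(dx)$ is $\lesssim_p c$ for every fixed $p\in\R$ and $0\leq j\leq k$. By the last formula, it then has norm $\lesssim_p c$ on every $\cH^p$. Since $r^p=e^{p\eps x}$, we see from \eqref{eq:symbols} that $A_1-\jb\partial=O_w(\eps)$. Likewise
\begin{equation}\label{eq:Dinv}
D^{-1}=\eps A_1^{-1}r\quad\text{and}\quad D^{-1}\Lambda=A_1^{-1}r\partial_x\quad\text{map $\cH^p$ to $\cH^{p-1}$, with norms $O(\eps)$ and $O(1)$.}
\end{equation}

\begin{lem}\label{lem:max}
Fix $0<\beta<1$, and let $A$ be $\jb\partial$ or $A_1$. Let $g\in C^2(\R)$ tend to zero at infinity and solve $Ag=Ug$, where $|U|\leq\frac12\sqrt{1-\beta^2}$ for $|x|\geq x_0$. If $0\leq g\leq1$ on $[-x_0,x_0]$, then $0\leq g\leq e^{\beta(x_0-|x|)}$ on $\R$.
\end{lem}

\begin{proof}
We have $Ae^{\pm\beta x}=(\sqrt{1-\beta^2}+O(\eps))e^{\pm\beta x}$. So each of the functions $G=g$ and $G=e^{\beta(x_0\pm x)}-g$ satisfies $(A-U)G\geq0$ for $|x|\geq x_0$, and $G\geq0$ for $|x|\leq x_0$. At a negative minimum of $G$, the sign of the kernel would give $(A-U)G\leq(A1-U)G<0$.
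\end{proof}

\section{The approximate solution}

As $m\to\infty$, the wall of the droplet is described by a one-dimensional problem.

\begin{lem}\label{lem:wall}
There is a smooth, odd, increasing function $\phi$ with $\phi(\pm\infty)=\pm\frac\pi2$ such that $f=\cos\phi>0$ and $z=\sin\phi$ satisfy
\begin{equation}\label{eq:wall}
\jb\partial f=\mu f,\qquad|\partial|z=\mu z,\qquad\mu\in H^\infty(\R).
\end{equation}
The functions $f$, $\phi'$ and their derivatives decay exponentially. The operators
\[
L_1=f|\partial|f+z\jb\partial z-\mu,\qquad L_2=\jb\partial-\mu
\]
are Fredholm of index zero from $H^{j+1}$ to $H^j$, and their kernels are spanned by $\phi'$ and $f$ respectively.
\end{lem}

\begin{proof}
{\it (i): Existence.} Fix a smooth odd nondecreasing $z_*$ which equals $\operatorname{sgn}x$ for $|x|\geq1$. Consider pairs with $f^2+z^2=1$, $f$ even, $z$ odd, $f\in H^{\frac12}$ and $z-z_*\in H^{\frac12}\cap L^1$. Among them we minimise
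\[
\jb{f,\jb\partial f}+\|z-z_*\|_{\dot H^{1/2}}^2+2\jb{z-z_*,|\partial|z_*}=\jb{f,\jb\partial f}+\frac1\pi\int_0^\infty\frac{\|\Delta_hz\|_{L^2}^2-\|\Delta_hz_*\|_{L^2}^2}{h^2}\,dh .
\]
For $|t|<1$ define $a_t$ by $\int(1_{z>t}-1_{x>a_t})\,dx=0$. Let $z^\sharp$ be the nondecreasing function with $\{z^\sharp>t\}=(a_t,\infty)$. For $h>0$,
\[
\|\Delta_hz\|_{L^2}^2\geq2\iint_{s<t}\big|\{z(\cdot+h)>t\}\setminus\{z>s\}\big|\,ds\,dt\geq2\iint_{s<t}(h+a_s-a_t)_+\,ds\,dt=\|\Delta_hz^\sharp\|_{L^2}^2 .
\]
Since $z$ is odd, so is $z^\sharp$, and $(1-(z^\sharp)^2)^{\frac12}$ is the symmetric decreasing rearrangement of $|f|$. That rearrangement does not increase $\jb{f,\jb\partial f}$, by Riesz's inequality; see \cite[7.17]{LL}. We may therefore assume that $f\geq0$ and that $z$ is nondecreasing. Then $|z-\operatorname{sgn}x|\leq f^2$, so the functional controls $f$ and $z-z_*$ in $H^{\frac12}$. Helly's theorem and lower semicontinuity give a minimiser $(f,z)=(\cos\phi,\sin\phi)$. The function $\phi$ is bounded, monotone and in $H^{\frac12}_{loc}$, hence uniformly continuous.

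{\it (ii): Regularity.} The distribution $f|\partial|z-z\jb\partial f$ is odd, and it vanishes on odd test functions by minimality. So it vanishes. In other words, in the weak sense,
\[
\frac1\pi\int\frac{\sin(\phi(x)-\phi(x'))}{(x-x')^2}\,dx'=z\,(\jb\partial-|\partial|)f .
\]
Apply $\Delta_h$ and test with $\Delta_h\phi$. For $|x-x'|$ small we have $|\phi(x)-\phi(x')|\leq\frac\pi3$, and in this range $\sin'\geq\frac12$. The rest of the integral and the right hand side contribute $O(\|\Delta_h\phi\|_{L^2}^2)$. Hence
\[
\|\Delta_h\phi\|_{H^{1/2}}^2\lesssim\|\Delta_h\phi\|_{L^2}^2\lesssim\|\Delta_h\phi\|_{L^1}\|\Delta_h\phi\|_{H^{1/2}},\qquad\|\Delta_h\phi\|_{L^1}=\pi|h| .
\]
Thus $\phi'\in H^{\frac12}$, and the equations in \eqref{eq:wall} hold with $\mu=f(\jb\partial-|\partial|)f-\frac12\Gamma(f,f)-\frac12\Gamma(z,z)$. If $f',z'\in H^s$ with $s\geq\frac12$, the proof of Lemma~\ref{lem:Gamma} gives $\mu\in H^{s+\frac12}$, and then \eqref{eq:wall} gives $f',z'\in H^{s+\frac12}$. So $\mu,\phi'\in H^\infty$. At a zero of $f$ we would have $\jb\partial f<0$, so $f>0$. Exponential decay follows from Lemma~\ref{lem:max} and interpolation.

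{\it (iii): The kernels.} Both operators are relatively compact perturbations of $\jb\partial$, so their essential spectrum is $[1,\infty)$. We use the Perron-Frobenius argument. Suppose the kernel of such an operator is strictly negative off the diagonal. Then replacing $\zeta$ by $|\zeta|$ strictly lowers the quadratic form unless $\zeta$ has one sign, and a nonnegative eigenfunction has no zeros. Hence the lowest eigenvalue is simple, with a positive eigenfunction. As $L_2f=0$ and $f>0$, this settles $L_2$.

We consider $L_1$ separately on even and on odd functions of $x$, as an operator on $(0,\infty)$. There its kernel is
\[
-\big(k_0(x-x')\pm k_0(x+x')\big)f(x)f(x')-\big(k_1(x-x')\mp k_1(x+x')\big)z(x)z(x')<0,
\]
so the argument applies in both cases. We have $L_1\phi'=0$ and $\phi'\geq0$. Hence $\phi'>0$ on $(0,\infty)$, and $\phi'$ spans the even part of the kernel. Next, $\phi(\lambda x)$ solves $f|\partial|z=z(\lambda^2-\partial^2)^{\frac12}f$. Differentiating at $\lambda=1$ gives
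\[
L_1(x\phi')=z\jb\partial^{-1}f>0\qquad\text{on }(0,\infty).
\]
If $L_1$ had a nonpositive eigenvalue on odd functions, pairing this identity with the lowest eigenfunction would give a contradiction.
\end{proof}

We now bend the wall into a circle. The radiation is suppressed for the moment by cutting off the term containing $\omega$ at the radius $R=m^{0.995}$.

\begin{lem}\label{lem:ring}
There are $\omega=\frac1\pi\log m+O(1)$ and real profiles $F\geq0$ of type $1$ and $Z$ of type $0$, with $F^2+Z^2=1$, such that
\begin{equation}\label{eq:ring}
F(DZ+\omega\chi_R)=Z\,DF .
\end{equation}
We have $\|F-f\|_{H^{20}(dx)}+\|Z-z\|_{H^{20}(dx)}\lesssim\eps$ and
\begin{equation}\label{eq:decay}
|\partial_x^jF|\lesssim e^{-0.995|x|},\qquad j\leq20 .
\end{equation}
The equivariant map $Q_0$ with profile $q_0=(F,0,Z)$ is smooth. The function $\fe=Q_0\cdot DQ_0$ is nonnegative, and $\eps r\fe\to\mu$ in $C^k_b(dx)$ as $m\to\infty$.
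\end{lem}

\begin{proof}
Put $F=\cos(\phi+\zeta)$, $Z=\sin(\phi+\zeta)$ and $\nu=\eps\omega$. Then \eqref{eq:ring} becomes
\[
\mathcal M(\zeta,\nu):=F(A_0Z+\nu r\chi_R)-ZA_1F=0 .
\]
Let $\nu_0=\frac\eps\pi\log m$. Since $\widehat{z'}$ is a Schwartz function with $\widehat{z'}(0)=2$, we get from \eqref{eq:symbols}
\[
(A_0-|\partial|)z=\frac\eps{2\pi}\int\frac{d(m\xi)}{i\xi}\,\widehat{z'}(\xi)e^{ix\xi}\,d\xi=-\nu_0+O(\eps\jb x).
\]
This function is also $O(\nu_0)$ uniformly in $x$, and its derivatives are $O(\eps)$. Therefore $\|\mathcal M(0,\nu_0)\|_{H^l}\lesssim\eps$, where $l$ is a large fixed integer. Note that $\nu_0R\to0$. Consequently, on any ball $\|\zeta\|_{H^{l+1}}+|\nu-\nu_0|\leq C\eps$, the differential of $\mathcal M$ differs by $o(1)$ from $(\dot\zeta,\dot\nu)\mapsto L_1\dot\zeta+\dot\nu f$. As $\int f\phi'\neq0$, the latter map is an isomorphism from $\{\dot\zeta\in H^{l+1}:\dot\zeta\perp\phi'\}\times\R$ onto $H^l$. The contraction principle gives a solution in such a ball.

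It follows that $\eps r\fe=FA_1F+ZA_0Z\to\mu$. Equation \eqref{eq:ring} implies
\begin{equation}\label{eq:Feq}
DF=(\fe+\omega\chi_RZ)F,
\end{equation}
that is, $A_1F=UF$ with $U\to\mu$ uniformly. Lemma~\ref{lem:max} with $\beta=0.998$ gives $F\geq0$. Together with interpolation it gives \eqref{eq:decay}, if $l$ is large enough. In particular $Q_0\in H^k_{ul}(\R^2)$. Finally $\fe=-\frac12\Gamma(Q_0,Q_0)\geq0$, and the equation $DQ_0=(\fe+\omega\chi_RZ)Q_0-\omega\chi_Re_3$ shows that $Q_0\in H^j_{ul}$ implies $Q_0\in H^{j+1}_{ul}$.
\end{proof}

\section{The main estimates}

We keep $\omega$ from Lemma~\ref{lem:ring}, and let $b$ vary in $[\delta^{2.1},\delta^{1.9}]$. We use the frame $N=(Z,i,-F)$ along $q_0$. For a profile $v$ of type $1$, the function $q=\Sigma(v)$ is the profile of an $m$-equivariant map. By Lemma~\ref{lem:chart}, equation \eqref{eq:profile} is equivalent to the vanishing of
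\begin{equation}\label{eq:F}\begin{split}
\mathcal F(v)&=-i\ell\cdot(q\times Dq-\omega e_3\times q-b\Lambda q)=\ell\cdot(Dq+\omega e_3+ib\Lambda q)\\
&=P_bv+T(v)+\omega\big(-F+(1-Z)v+\tfrac14Fv^2\big)-\sum_jv^j\big([D,c_j]+ib\Lambda c_j\big)\cdot q ,
\end{split}\end{equation}
where
\[
P_b=D-\omega+ib\Lambda .
\]
In the last two terms of \eqref{eq:F}, we single out the parts which are constant or linear in $v$ and do not contain $b$. This gives
\[
\mathcal F(v)=P_bv-Kv-E+T(v)+\cB(v),
\]
where
\[
E=\omega(1-\chi_R)F,\qquad Kv=\cV v+K_1\Re v,\qquad\cV=\fe-\omega(1-Z),\qquad K_1=-Z[D,Z]-F[D,F].
\]
The solution and the source will be measured in the norms
\[
\|v\|_X=\sup_y\Big(\frac{|v(y)|}{\jb y^{-\frac12}+b^{\frac12}}+\jb y^{\frac12}\|\nabla v\|_{H^{k-1}(B(y,1))}\Big),\qquad\|g\|_Y=\sup_y\frac{\jb y^{\frac12}\|g\|_{H^k(B(y,1))}}{\jb y^{-1}+b}.
\]
For a profile, the factor $\jb y^{\frac12}$ converts the norm on $B(y,1)$ into the norm on the shell $\mathcal A_{|y|}$, where $\mathcal A_\rho=\{|r-\rho|<1\}$. Thus $\cH^+\subset Y$. Also $X\subset H^k_{ul}\subset\cH^-$, and $X$ is a Banach algebra.

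The operator $iP_b$ generates the group
\[
S_b(s)g(y)=e^{-i\omega s}(e^{itD}g)(\lambda y),\qquad\lambda=e^{-bs},\quad t=\frac{1-\lambda}b .
\]
We invert $P_b$ by $G_b=-i\int_0^\infty S_b(s)\,ds$. For $b=0$ we take $\lambda=1$ and $t=s$, so that $G_0=(D-\omega+i0)^{-1}$.

\begin{prop}\label{prop:main}
If $\|v\|_X,\|v'\|_X\leq\eta\leq1$, then
\begin{gather}
\|T(v)-T(v')\|_Y\lesssim\eta^2\|v-v'\|_X,\label{eq:T}\\
\|\cB(v)-\cB(v')\|_{\cH^+}\lesssim m^C(b+\eta)\|v-v'\|_X,\qquad\|\cB(0)\|_{\cH^+}\lesssim m^Cb,\qquad\|E\|_{\cH^+}\lesssim m^C\delta^{0.99}.\label{eq:B}
\end{gather}
Furthermore, there is a real-linear map $g\mapsto(v,\gamma)$ from $Y$ to $X\times\R$ such that
\begin{equation}\label{eq:linear}
(P_b-K)v+i\gamma F=g,\qquad v=G_bP_bv,\qquad\|v\|_X+|\gamma|\lesssim m^C\|g\|_Y .
\end{equation}
On bounded sets of $Y$, this map is jointly sequentially continuous in $(b,g)$ with respect to convergence in distributions.
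\end{prop}

We first prove three lemmas. In the first one it is essential that the constants do not depend on $m$.

\begin{lem}\label{lem:local}
We have $\|G_bg\|_{\cH^-}\lesssim\|g\|_{\cH^+}$ and $\|\jb y^{-\frac54}(G_b-G_0)g\|_{L^2}\lesssim b^{\frac1{13}}\|g\|_{\cH^+}$. Also, $G_0$ maps $\jb y^{-\frac54}L^2$ to $\jb y^{\frac54}L^2$.
\end{lem}

\begin{proof}
Off the light cone, the kernel of $e^{itD}$ has modulus $\frac t{2\pi}|t^2-|y|^2|^{-\frac32}$. Splitting both input and output at $|y|=t/4$, we find that $\jb y^{-\frac54}e^{itD}\jb y^{-\frac54}$ has norm $\lesssim\jb t^{-\frac54}$ on $L^2$. This gives the last assertion.

Next, $\|h(\lambda\,\cdot)\|_{\cH^-}\lesssim\lambda^{\frac14}\|h\|_{\cH^-}$ for $\lambda\leq1$. Indeed, the term with $j$ derivatives equals $\lambda^{j+\frac14}\|(\lambda^2+|y|^2)^{-\frac58}\nabla^jh\|_{L^2}$. For $j\geq2$ the bound is immediate, and for $j\leq1$ we use $h\in C^1$ and $h(0)=0$ near the origin. Hence
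\[
\|S_b(s)\|_{\cH^+\to\cH^-}\lesssim\lambda^{\frac14}\jb t^{-\frac54}.
\]
The integral of this over $s>s_1$ is $\lesssim\jb{s_1}^{-\frac14}+b^{\frac14}$. Since $|t-s|\leq bs^2$ and $1-\lambda\leq bs$, we also have $\|\jb y^{-\frac54}(S_b(s)-S_0(s))g\|_{L^2}\lesssim b\jb s^2\|g\|_{H^1}$. Splitting the integral at $s_1=b^{-\frac4{13}}$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:global}
We have $\|G_bg\|_X\lesssim m^C\|g\|_Y$ and $P_bG_bg=g$.
\end{lem}

\begin{proof}
Let $\|g\|_Y=1$, and note that $\log\frac1b\lesssim m^2$.

{\it (i): The free flow.} We claim that for $0\leq t\leq\frac1b$,
\begin{equation}\label{eq:shell}
\|e^{itD}g\|_{H^k(\mathcal A_\rho)}+\|De^{itD}g\|_{H^{k-1}(\mathcal A_\rho)}\lesssim m^C\big(\jb{t-\rho}^{-1}+b\big).
\end{equation}
The function $Dg$ satisfies the same bounds as $g$ with one derivative less, so it suffices to treat the first term. The derivatives of $g$ are sums of functions with angular momentum $l$, $|l-m|\leq k$. On these, $r^{\frac12}e^{itD}r^{-\frac12}$ has the kernel $\int_0^\infty e^{it\xi}\mathsf j(r\xi)\mathsf j(r'\xi)\,d\xi$ with respect to $dr'$, where $\mathsf j(\tau)=\tau^{\frac12}J_l(\tau)$. Write $\mathsf j=2\Re(e^{i\tau}a)$ with $a=\frac12e^{-i\tau}(\mathsf j-i\mathsf j')$. Then $a(0)=0$, and Bessel's equation gives $|a'|\leq l^2\tau^{-2}|\mathsf j|$. Since $|J_l(\tau)|\leq\min(1,\tau)$, the total variation of $a$ is $O(m^2)$. One integration by parts bounds the kernel by $Cm^4\sum_{\pm,\pm}|t\pm r\pm r'|^{-1}$. Together with unitarity, this gives
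\[
\|1_{\mathcal A_\rho}e^{itD}1_{\mathcal A_{\rho'}}\|_{L^2\to L^2}\lesssim m^4\sum_{\pm,\pm}\jb{t\pm\rho\pm\rho'}^{-1}.
\]
For $|\rho-\rho'|\geq\frac6b$ we use instead the bound $b^{-1}|\rho-\rho'|^{-2}$, which follows from the planar kernel. Summing against $\jb{\rho'}^{-1}+b$ over integers $\rho'$ costs a factor $\log\frac1b$ and gives \eqref{eq:shell}.

{\it (ii): Derivatives of $G_bg$.} Fix $y$ with $|y|=r$. Put $\sigma(s)=t-\lambda r$ and $\theta(s)=\jb\sigma^{-1}+b$. Then $\sigma'=1-b\sigma>0$. We have $\sigma'\geq\frac12$ where $|\sigma|\leq\frac1{2b}$, and $\theta\lesssim b$ elsewhere. Hence
\begin{equation}\label{eq:theta}
\int_I\theta\,ds\lesssim\log\tfrac1b\qquad\text{for every interval $I$ of length }\tfrac1b .
\end{equation}
Across such an interval $\lambda$ drops by the factor $e$. By \eqref{eq:shell} and Sobolev's inequality,
\[
\|\nabla^jS_b(s)g\|_{L^2(\mathcal A_r)}\lesssim m^C\lambda\theta\quad(2\leq j\leq k),\qquad|\nabla S_b(s)g(y)|\lesssim m^C\lambda\jb{\lambda r}^{-\frac12}\theta\leq m^C\lambda^{\frac12}\jb r^{-\frac12}\theta .
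\]
Integrating with \eqref{eq:theta} gives the required bound for $\nabla G_bg$. Since $S_b(s)g$ vanishes at the origin, it decays exponentially in $H^k_{loc}$. It is also bounded uniformly in $s$ and $y$, and so $P_bG_bg=g$.

{\it (iii): The size of $G_bg$.} Let $h(s)=(e^{itD}g)(\lambda y)$. By \eqref{eq:shell},
\[
|h|\lesssim m^C\jb{\lambda r}^{-\frac12}\theta,\qquad|h'|\lesssim m^C(\lambda+b\lambda r)\jb{\lambda r}^{-\frac12}\theta\leq m^C\big(\lambda^{\frac12}\jb r^{-\frac12}+b^{\frac12}(b\lambda r)^{\frac12}\big)\theta .
\]
The range $b\lambda r\geq1$ contributes $O(m^Cb^{\frac12})$ to $\int e^{-i\omega s}h\,ds$, by \eqref{eq:theta}. On the range $b\lambda r<1$ we integrate by parts, using $\omega\geq1$. Both the boundary term and $\int|h'|\,ds$ are $O(m^C(\jb r^{-\frac12}+b^{\frac12}))$.
\end{proof}

By \eqref{eq:decay}, $F$ and $1-Z$ are $O(m^C\min(1,r^{-m/2}))$, together with their derivatives. So $K$ maps $\cH^-$ to $\cH^+$ with norm $O(m^C)$. For $r,\rho\geq16$ we have the better bounds
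\begin{equation}\label{eq:tails}
|\nabla^j\cV|\lesssim r^{-3}\quad(j\leq k),\qquad\|(1-\chi_\rho)K_1\|_{\cH^-\to\cH^+}\lesssim m^C\rho^{-\frac m4}.
\end{equation}
The first follows from the integral formula for $DQ_0$. In the second, all terms of $K_1v$ have an outer factor $F$ or $1-Z$, except for $ZD((1-Z)v)$. In that term we split $1-Z$ with the cutoff $\chi_{\sqrt\rho}$, and use \eqref{eq:kernel} for the inner part and \eqref{eq:decay} for the outer part.

\begin{lem}\label{lem:invert}
Let $\Pi h=F\int(\phi'\Re h+if\Im h)\,dx$. Then $1-KG_b+\Pi$ has an inverse of norm $O(1)$ on $\cH^+$.
\end{lem}

\begin{proof}
{\it (i): The operator $\cT=1-KD^{-1}+\Pi$.} We have $\cT=r^{-1}L^\eps A_1^{-1}r+\Pi$, where
\[
L^\eps v=\eps r(D-K)v=(ZA_1Z+FA_0F)\Re v+iA_1\Im v-\eps r\cV v .
\]
Let $\cT_0=(L_1\Re+iL_2\Im)\jb\partial^{-1}+\Pi_0$, where $\Pi_0$ is defined like $\Pi$ with the prefactor $f$ in place of $F$. This operator is Fredholm of index zero on $H^j(dx)$. Suppose $\cT_0h=0$. Pairing the real part with $\phi'$ and the imaginary part with $f$ shows that $\Pi_0h=0$. By Lemma~\ref{lem:wall}, $h=\jb\partial(a\phi'+ia'f)$ with $a,a'\in\R$, and then $\Pi_0h=0$ forces $h=0$. Thus $\cT_0$ is invertible. Since $e^{-\beta x}\cT_0e^{\beta x}$ is analytic in $\beta$ near $0$, we get $\cT_0^{-1}=O_w(1)$.

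By Lemma~\ref{lem:ring}, we have $Z\to z$, $\eps r\cV\to\mu$ and $r^pF\to f$ for each fixed $p$. With \eqref{eq:symbols} this gives $\cT-\cT_0=O_w(o(1))$. Here only unweighted bounds for $A_0$ are needed, because it stands between two factors $F$. Hence $\cT^{-1}=O_w(1)$. Moreover $L^\eps-A_1=O_w(1)$, because $F^2+Z^2=1$. It follows that $KD^{-1}=O_w(1)$ and $KD^{-1}\Lambda=O_w(m)$.

{\it (ii): The operator $K(G_b-D^{-1})$ has norm $o(1)$ on $\cH^+$.} We use the identity
\[
G_b-D^{-1}=D^{-1}(\omega-ib\Lambda)G_b .
\]
By \eqref{eq:Dinv} and Lemma~\ref{lem:local}, it shows that $G_b$ maps $\cH^+$ to $\cH^{-9/4}$ with norm $O(\eps\omega)$. Applying $K$ to the identity, we find that $K(G_b-D^{-1})$ has norm $O(\eps\omega^2+mb)$ between these spaces. For $\rho\geq16$ we use this on the support of $\chi_\rho$, and \eqref{eq:tails} elsewhere. The result is
\[
\|K(G_b-D^{-1})\|_{\cH^+\to\cH^+}\lesssim\rho^4(\eps\omega^2+mb)+\rho^{-\frac12}+m^C\rho^{-\frac m4}.
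\]
Let first $m\to\infty$ and then $\rho\to\infty$. The lemma follows by a Neumann series.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
For \eqref{eq:T} it suffices to show that $\Gamma_3$ maps $X^3$ to $Y$. Take arguments of norm one, and let $\mathsf w(y)=\jb y^{-\frac12}+b^{\frac12}$. We estimate the integral defining $\Gamma_3$ in $H^k(B(y,1))$, writing $h$ for the increment. The part $|h|\leq1$ is $O(\jb y^{-1}\mathsf w)$. This follows from Lemma~\ref{lem:Gamma}, after subtracting local means from the first two arguments and localising. The rest is bounded by
\[
\int_{1\leq|h|\leq\jb y/2}\min\big(|h|^2\jb y^{-1},\mathsf w(y)^2\big)\,\mathsf w(y)\,\frac{dh}{|h|^3}+\int_{|h|\geq\jb y/2}\big(\mathsf w(y)+\mathsf w(y+h)\big)^3\frac{dh}{|h|^3}\lesssim\jb y^{-\frac12}\mathsf w(y)^2,
\]
as required. Next, each $c_j$ is a constant plus a function which is $O(m^C\min(1,r^{-m/2}))$ with its derivatives. So $[D,c_j]$ and $\Lambda c_j$ map $H^k_{ul}$ to $\jb y^{-3}H^k_{ul}$ with norm $O(m^C)$. Since $H^k_{ul}$ is an algebra, \eqref{eq:B} follows from \eqref{eq:F} and \eqref{eq:decay}.

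Given $g\in Y$, put $h=(1-KG_b+\Pi)^{-1}KG_bg$ and $v=G_b(g+h)$. Then
\[
(P_b-K)v=g-\Pi h=g-(\gamma'+i\gamma)F,\qquad\|v\|_X+|\gamma|+|\gamma'|\lesssim m^C\|g\|_Y ,
\]
with $\gamma,\gamma'$ real. We remove $\gamma'$ by changing the radius of the droplet. By \eqref{eq:ring}, the map $q=q_0(\lambda r)$ satisfies
\[
N(\lambda r)\cdot(Dq+\omega e_3)=\omega\big(\lambda\chi_R(\lambda r)-1\big)F(\lambda r).
\]
For this $q$ we have $\ell=(1+O((\lambda-1)^2))N(\lambda r)$. Differentiating at $\lambda=1$, we find that $v_\Lambda=Z\Lambda F-F\Lambda Z$ satisfies
\[
(P_b-K)v_\Lambda=\omega F-E-\Lambda E+ib\Lambda v_\Lambda=\omega F+O_Y(\delta^{0.98}).
\]
Also $v_\Lambda=G_bP_bv_\Lambda$, since $S_b(s)v_\Lambda\to0$ in $\cH^-$. Thus $v+\gamma'\omega^{-1}v_\Lambda$ solves \eqref{eq:linear} up to an error of size $m^C\delta^{0.98}\|g\|_Y$ in $Y$. A Neumann series removes this error.

Finally, $G_bg$ has the asserted continuity in $(b,g)$, by dominated convergence in $s$. The solution operator inherits it, because it is built from $G_b$ and fixed weakly continuous operators by uniformly convergent series.
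\end{proof}

\section{The iteration}\label{sec:iteration}

Here we prove Theorem~\ref{thm:profile}. We first solve the equation up to one real parameter.

\begin{prop}\label{prop:iteration}
For each $b\in[\delta^{2.1},\delta^{1.9}]$ there are $v\in X$ and $\gamma\in\R$ with
\[
\mathcal F(v)+i\gamma F=0,\qquad v=G_bP_bv,\qquad\|v\|_X+|\gamma|\leq\delta^{0.98},
\]
and $\gamma$ depends continuously on $b$.
\end{prop}

\begin{proof}
Let $v^{(0)}=0$, and let $(v^{(j+1)},\gamma^{(j+1)})$ be the solution of \eqref{eq:linear} with $g=E-T(v^{(j)})-\cB(v^{(j)})$. By Proposition~\ref{prop:main} this is a contraction on the ball of radius $\delta^{0.98}$, uniformly in $b$. On bounded subsets of $X$, convergence in distributions implies convergence in $C^2_{loc}$, and hence it is preserved by $T$ and $\cB$. So each $\gamma^{(j)}$ is continuous in $b$, and so is the uniform limit.
\end{proof}

We have to choose $b$ so that $\gamma=0$. Put
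\[
g=P_bv+T(v)=Kv+E-\cB(v)-i\gamma F .
\]
Since $v=G_bg-G_bT(v)$, Proposition~\ref{prop:main} and Lemmas~\ref{lem:local} and~\ref{lem:global} give
\begin{equation}\label{eq:g}
\|g\|_{\cH^+}\lesssim m^C\delta^{0.98},\qquad\|\jb y^{-\frac54}(v-G_0g)\|_{L^2}\leq\delta^{1.1}.
\end{equation}
Let $\sJ(r)=J_m(\omega r)$ and $\sH(r)=H^{(2)}_m(\omega r)$, and let $(h,h')=\int_0^\infty hh'\,r\,dr$ be the bilinear pairing of profiles. The amplitude of the outgoing wave is $(\sJ,g)$.

\begin{lem}\label{lem:radiation}
We have $\delta\leq|(\sJ,g)|\leq\delta^{0.97}$.
\end{lem}

\begin{proof}
The upper bound follows from \eqref{eq:g}. For the lower bound we use the following classical facts, where $H_m=H_m^{(2)}$.
\begin{itemize}
\item[(a)] $|H_m(\tau)|$ decreases and $\tau^m|H_m(\tau)|$ increases on $(0,\infty)$.
\item[(b)] $|J_mH_m|\lesssim m^{-\frac23}$ on $(0,\infty)$.
\item[(c)] $|J_mH_m|=\frac{1+o(1)}{\pi m}$ and $J_m(\tau)=(1+o(1))\frac{(\tau/2)^m}{m!}$, uniformly for $0<\tau\leq m^{0.4}$.
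\end{itemize}
The first part of (a) follows from Nicholson's formula \cite[13.73]{W}. The second part follows from the first, since the recurrence relations give $\tau^{-2m}(\tau^{2m}|H_m|^2)'=-\tau^{2m-2}(\tau^{2-2m}|H_{m-1}|^2)'$. Facts (b) and (c) follow from the uniform asymptotics for large order \cite[Ch.~11, \S10]{O}.

{\it (i): A distorted wave.} We have $G_0=2\omega(-\triangle-\omega^2+i0)^{-1}+(D+\omega)^{-1}$. Its kernel on profiles of type $1$ is therefore
\begin{equation}\label{eq:G0}
G_0(r,r')=-i\pi\omega\,\sJ(r_<)\sH(r_>)+\mathsf k(r,r'),\qquad0\leq\mathsf k\leq\varkappa^m\mathsf k_0 ,
\end{equation}
where $\mathsf k_0$ is the kernel of $D^{-1}$ on radial functions. To see the bounds on $\mathsf k$, note that the Poisson kernel has positive angular Fourier coefficients, as in \eqref{eq:kernel}. Hence $\mathsf k$ lies between $0$ and the kernel of $D^{-1}$. The latter is $r_>^{-1}\sum_jd_j'd_{j+m}'\varkappa^{m+2j}$, where the Taylor coefficients $d'_j$ of $(1-\varkappa)^{-\frac12}$ are decreasing.

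Let $R_1=m^{\frac13}$, $\cV_{in}=\chi_{R_1}\cV$, $\cV_{out}=\cV-\cV_{in}$ and $\Theta=\min(|\sH|^{-1},m)$. By (a), $\Theta$ is nondecreasing and $r^{-m}\Theta$ is nonincreasing. By (a) and (b),
\[
|\sJ|\lesssim m^{-\frac23}\Theta,\qquad|G_0(r,r')|\,\frac{\Theta(r')}{\Theta(r)}\lesssim\omega m^{-\frac23}+\mathsf k_0(r,r').
\]
By \eqref{eq:tails}, the norm of $G_0\cV_{out}$ on $\Theta L^\infty$ is then $\lesssim\omega m^{-\frac23}R_1^{-1}+R_1^{-2}\lesssim m^{-\frac23}$. So the equation $w=\sJ+G_0\cV_{out}w$ has a solution with $|w-\sJ|\lesssim m^{-\frac43}\Theta$. In particular $|w|\lesssim1$, and (c) gives
\begin{equation}\label{eq:w}
|w-\sJ|\leq\tfrac12\sJ,\qquad|w|\leq\delta^{0.6}\qquad\text{for }r\leq2R_1 .
\end{equation}
Since $G_0$ is symmetric,
\begin{equation}\label{eq:dual}
(\sJ,h)=(w,h-\cV_{out}G_0h)\qquad\text{for }h\in\cH^+ .
\end{equation}

{\it (ii): Reduction to the approximate solution.} We have
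\[
g-\cV_{out}G_0g=E+\cV_{in}v+K_1\Re v-i\gamma F-\cB(v)+\cV_{out}(v-G_0g).
\]
When paired with $w$, all terms except $E$ give $o(\delta)$. For the last two this follows from \eqref{eq:B} and \eqref{eq:g}. The other three are $O(m^C\delta^{0.98})$ in $\cH^+$. On $r\leq2R_1$ they gain the factor $\delta^{0.6}$ from \eqref{eq:w}. On $r\geq R_1$, the terms $K_1\Re v$ and $\gamma F$ gain $R_1^{-\frac m4}=\delta^{\frac1{12}}$, by \eqref{eq:tails} and \eqref{eq:decay}. Hence $(\sJ,g)=(w,E)+o(\delta)$.

Next apply \eqref{eq:dual} to $h=(D-\omega)F$. Here $G_0h=F$ and $(\sJ,h)=0$, while $h=\cV F-ZE$ by \eqref{eq:Feq}. This gives $(w,ZE)=(w,\cV_{in}F)$. As $\|(1-Z)E\|_{\cH^+}\leq\delta^2$, we arrive at
\[
(\sJ,g)=(w,\cV_{in}F)+o(\delta).
\]

{\it (iii): Positivity.} By (c), $\sJ=(1+o(1))J_m(\omega)e^x$ for $r\leq2R_1$. Recall that $\fe\geq0$, $F\geq0$ and $dr=\eps r\,dx$. Using \eqref{eq:w}, we get
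\[
\frac{\Re(w,\cV_{in}F)}{J_m(\omega)}\geq\frac13\int_{r\leq R_1}(\eps r\fe)F\,e^xr\,dx-2\eps\omega\int(1-Z)F\,e^xr^2\,dx .
\]
The first integrand is nonnegative and converges locally uniformly to $\mu fe^x\not\equiv0$. The second integral is bounded, by \eqref{eq:decay}, and $\eps\omega\to0$. So the right hand side is bounded below by a positive constant. Finally $J_m(\omega)\geq\frac12(\omega/2)^m\delta$, and $\omega\to\infty$.
\end{proof}

\begin{lem}\label{lem:balance}
There is $b\in(\delta^{2.1},\delta^{1.9})$ for which $\gamma=0$.
\end{lem}

\begin{proof}
By \eqref{eq:F} and Lemma~\ref{lem:chart}, the equation $\mathcal F(v)=-i\gamma F$ means that
\[
q\times Dq-\omega e_3\times q-b\Lambda q=\gamma F\,\partial_{\Re v}\Sigma(v).
\]
With $\psi=q_1+iq_2$, the third component reads $\Im(\bar\psi D\psi)-b\Lambda q_3=-\gamma F(F+O(|v|))$. We integrate this over $\R^2$ against $\chi_\rho$, where $\rho=\delta^{-\frac14}$. We have $\int F^2dy\sim\eps$ and
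\[
\int\chi_\rho\Lambda q_3\,dy=\int(2\chi_\rho+\Lambda\chi_\rho)(1-q_3)\,dy=2\int(1-Z)\,dy+o(1)=4\pi+o(1).
\]
Therefore
\begin{equation}\label{eq:balance}
(1+o(1))\,\gamma\int F^2dy=(4\pi+o(1))\,b-\mathcal I(\psi),
\end{equation}
where the flux is
\[
\mathcal I(\psi)=\int\chi_\rho\Im(\bar\psi D\psi)\,dy=\frac1{2i}\int\bar\psi\,[\chi_\rho,D]\psi\,dy .
\]
Write $\psi=v/(1+|v|^2/4)+\psi_c$. Every term of $\psi_c$ contains a factor $F$ or $1-Z$. So $\|[\chi_\rho,D]\psi_c\|_{L^1}\leq\delta^3$, by \eqref{eq:kernel} and \eqref{eq:decay}. The terms of order four and higher in $v$ contribute $O(\rho^2\delta^{3.9})$. Hence $\mathcal I(\psi)=\mathcal I(v)+o(\delta^2)$.

Now insert $Dv=\omega v+g-T(v)-ib\Lambda v$. The first term contributes nothing, and the last two contribute $O(\rho^2\delta^{3.8})$. In the term containing $g$, removing the cutoff costs $O(m^C\rho^{-\frac14}\delta^{1.96})=o(\delta^2)$. By \eqref{eq:g} and \eqref{eq:G0} we conclude that
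\[
\mathcal I(\psi)=\Im\int\overline{G_0g}\,g\,dy+o(\delta^2)=2\pi^2\omega\,|(\sJ,g)|^2+o(\delta^2).
\]
By Lemma~\ref{lem:radiation}, $\delta^2\leq\mathcal I(\psi)\leq\delta^{1.93}$. Thus \eqref{eq:balance} gives $\gamma<0$ at $b=\delta^{2.1}$ and $\gamma>0$ at $b=\delta^{1.9}$. Since $\gamma$ is continuous, it has a zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
For this $b$, the profile $\Sigma(v)$ defines a solution $Q\in H^k_{ul}$ of \eqref{eq:profile}. It has the stated values at $0$ and for $|y|\geq2$. It remains to prove smoothness and the bounds on derivatives.

We have $\Lambda D=D(\Lambda-1)$. Applying $\Lambda$ to \eqref{eq:profile} therefore shows that $\Lambda Q\in H^{k-1}_{ul}$ and $\Lambda^2Q\in H^{k-2}_{ul}$. Together with $\partial_\vartheta Q=me_3\times Q$, this gives $\jb y\nabla Q\in L^\infty$ and $\nabla^2Q\in H^{k-2}$. Once we know that $Q\in C_b^\infty$, the same argument bounds all $\Lambda^jQ$ and gives $|\nabla^jQ|\leq C_{j,m}\jb y^{-j}$.

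In the disc $|y|<\frac1b$ the operator $P_b$ is elliptic, and the other terms of $\mathcal F(v)$ are pseudolocal and lose no derivatives. So $Q$ is smooth there. For the remaining region we use the chart of the constant frame at $e_3$. Let $W$ be the coordinate of $Q$ in this chart, multiplied by $1-\chi_{1/(4b)}$, and let $\tilde Q$ be the map with coordinate $W$. Then $\|W\|_{C^2}^2\lesssim b\delta^{1.96}$, and $Q-\tilde Q\in C_c^\infty$ is supported in $|y|\leq\frac1{2b}$. Outside of that disc, Lemma~\ref{lem:chart} gives $P_bW+T(W)=-\ell\cdot D(Q-\tilde Q)$. For $|y|<\frac1b$ the left hand side is smooth. So on all of $\R^2$,
\[
P_bW=\mathcal G:=-T(W)+p_0+p_1W+p_2W^2,\qquad p_j\in H^\infty .
\]
We can take $p_1,p_2$ supported in $|y|\geq\frac3{4b}$, and then $|p_1|+|p_2|\lesssim b^3\|Q-\tilde Q\|_{L^1}=o(b)$.

Suppose that $\nabla^2W\in H^{l-2}$ for some $l\geq k$, and let $|\alpha|=l$. Differentiate the identity $W=S_b(s_1)W-i\int_0^{s_1}S_b(s)\mathcal G\,ds$ and let $s_1\to\infty$. This gives
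\[
\partial^\alpha W=-i\int_0^\infty\lambda^lS_b(s)\,\partial^\alpha\mathcal G\,ds\qquad\text{in }L^2 .
\]
Put $\|f\|_{(\eta)}=\sup_{|h|\leq\eta}\|\Delta_hf\|_{L^2}$. Since $\|\Delta_hS_b(s)f\|_{L^2}=\lambda^{-1}\|\Delta_{\lambda h}f\|_{L^2}$, we get $\|\partial^\alpha W\|_{(\eta)}\leq b^{-1}\|\partial^\alpha\mathcal G\|_{(\eta)}$.

By Lemma~\ref{lem:Gamma}, $\Gamma_3$ is bounded on $L^2$ in each argument when the other two are in $C^2_b$. Expand $\partial^\alpha\mathcal G$ by Leibniz' rule, and recall that $W\in C^{l-2}_b$ with $l\geq10$. The terms which do not contain $\partial^\alpha W$ or its conjugate lie in $H^1$. The other terms form a real-linear operator applied to $\partial^\alpha W$. Its norm on $L^2$ is at most $C(\|W\|_{C^2}^2+\|p_1\|_{L^\infty}+\|p_2\|_{L^\infty})\leq\frac b2$, with $C$ independent of $l$. When $\Delta_h$ falls on its coefficients, we get $O(|h|)$. Hence
\[
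\|\partial^\alpha W\|_{(\eta)}\leq\tfrac12\|\partial^\alpha W\|_{(\eta)}+C_{l,m}\,\eta ,
\]
and so $\partial^\alpha W\in H^1$. By induction, $Q\in C_b^\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:Main}}

Fix a profile from Theorem~\ref{thm:profile}. From now on constants may depend on it, and $x$ is again the space variable. After replacing $Q(y)$ by $Q(y/b)$, we have
\[
\Lambda Q+\Omega\,e_3\times Q=Q\times DQ,\qquad\Omega=\omega/b .
\]
We put the blow-up time at $0$, and write $\lambda=-t$, $s=-\log\lambda$. The self-similar solution is $U(t,x)=\cR_{\Omega s}Q(x/\lambda)$. We call $c$ a symbol of order $p$ if $|\nabla^jc|\lesssim_j\jb y^{p-j}$ for all $j$. Then $Q$ is a symbol of order $0$, and hence $DQ$ is a symbol of order $-1$.

\subsection{The ansatz}
Near $e_3$, let $\mathfrak n$ be the frame given by the stereographic coordinate lines. It satisfies $\mathfrak n(\cR_\beta p)=e^{i\beta}\cR_\beta\mathfrak n(p)$. Since $\R^2$ is contractible, there is a smooth frame $N$ along $Q$. We can arrange that $N=e^{il\vartheta}\mathfrak n(Q)$ for $|y|\geq1$, with some integer $l$. Along $U$ we use the frame $e^{i\Omega s}\cR_{\Omega s}N(x/\lambda)$, which equals $e^{il\vartheta}\mathfrak n(U)$ for $|x|\geq\lambda$. Away from $x=0$, the map $U$, this frame and their first time derivatives are bounded in $C_b^\infty$, uniformly in $t$.

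Define $\varpi:\R^n\to\R^2$ by $\varpi(x)=x$ if $n=2$, and by $\varpi(x',x_n)=(\varrho(|x'|),x_n)$ if $n\geq3$. Here $\varrho$ is smooth, nondecreasing, constant near $0$, and $\varrho(r)=r-1$ for $r\geq\frac12$. All our functions on $\R^n$, $n\geq3$, will be radial in $x'$. On $|\varpi|<\frac12$ we regard them as functions of $\varpi\in\R^2$. In this region, $D_{\R^n}$ acts on them as a classical pseudodifferential operator with principal symbol $|\xi|$. Hence
\begin{equation}\label{eq:order0}
D_{\R^n}-D_{\R^2}\ \text{ is locally a pseudodifferential operator of order $0$.}
\end{equation}

For small $\lambda$, let $U^\flat=U(t,\varpi)$ where $|\varpi|\leq\frac15$. Where $|\varpi|\geq\frac15$, define $U^\flat$ by multiplying the stereographic coordinate of $U(t,\varpi)$ by $\chi_{1/5}(\varpi)$. Then $U^\flat=e_3$ outside of a compact set. We continue the frame along $U^\flat$ by $e^{il\vartheta(\varpi)}\mathfrak n(U^\flat)$. By Lemma~\ref{lem:chart}, $u=\Sigma(v)$ solves \eqref{eq:hwm} if and only if
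\begin{equation}\label{eq:v}
v_t=iDv+iT(v)+B(t,v),\qquad B(t,v)=\sum_jv^j\big(\partial_tc_j-i[D,c_j]\big)\cdot\Sigma(v).
\end{equation}
For $t<0$ we have $c_j\in C_b^\infty$ and $B(t,0)\in H^\infty$. By Lemma~\ref{lem:Gamma}, \eqref{eq:v} is locally well-posed in $H^k(\R^n)$ for $k>\frac n2+2$, and $H^\infty$ regularity persists as long as the $H^k$ norm stays bounded.

Let $\tilde v=\chi_{1/20}(\varpi)v$, regarded as a function on $\R^2$. Let $\tilde u$ be the map with coordinate $\tilde v$ in the chart along the exact solution $U$. Then $\tilde v$ solves the planar version of \eqref{eq:v} with the source
\[
\mathcal E=\ell\cdot(\tilde u_t-\tilde u\times D\tilde u).
\]
Put $V(s,y)=e^{-i\Omega s}\tilde v(t,\lambda y)$. Let $c_j$ and $\Sigma$ now refer to the frame $N$ along $Q$. Then
\begin{equation}\label{eq:V}
V_s=(iD-\Lambda-i\Omega)V+iT(V)+\sum_jV^jM_j\cdot\Sigma(V)+\lambda e^{-i\Omega s}\mathcal E(t,\lambda y),
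\end{equation}
where
\[
M_j=a_j-i[D,c_j],\qquad a_j=\Lambda c_j+\Omega e_3\times c_j+i(1-j)\Omega c_j .
\]
The $a_j$ are symbols of order $-1$. Indeed $a_1=-Q\times DQ$, $a_2=-\bar a_0/4$, and $a_0=e^{il\vartheta}d\mathfrak n(Q)(Q\times DQ)$ for $|y|\geq1$. Since $U$ is a solution, $M_0\cdot Q=0$. We write \eqref{eq:V} as
\[
V_s=\cL V+\mathcal N(V)+\lambda e^{-i\Omega s}\mathcal E(t,\lambda y),
\]
with the linear part
\[
\cL=iD-\Lambda-i\Omega+M,\qquad MV=M_0\cdot\Re(\bar VN)+(M_1\cdot Q)V .
\]

\subsection{The linearised flow}
If $c$ is a symbol of order $-j\leq0$, then
\begin{equation}\label{eq:comm}
[D,c]:\jb y^pL^2\to\jb y^{p'}L^2\qquad\text{for }p<2,\quad p'>-2,\quad p'\geq p-1-j .
\end{equation}
Indeed, between dyadic shells of radii $\rho\leq\rho'$, in either direction, the norm of $[D,c]$ is $O(\rho^{1-j}\rho'^{-2})$. This follows from Lemma~\ref{lem:Gamma} if $\rho\sim\rho'$, and from the kernel otherwise. Schur's test then gives \eqref{eq:comm}. In particular $M$ is bounded on $L^2$. We now fix an integer $k>\frac n2+3+\|M\|_{L^2\to L^2}$, and let $\cX$ be the completion of $C_c^\infty(\R^2)$ in the norm
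\[
\|V\|_\cX^2=\|\jb y^{-\frac32}V\|_{L^2}^2+\|\nabla^kV\|_{L^2}^2 .
\]
By interpolation on balls, this norm controls $\|\jb y^{-\frac32}V\|_{H^k}$ and $\|\jb y^{-1}\nabla^{k-1}V\|_{L^2}$. So symbols of order $0$ are multipliers of $\cX$, and the norm $\|V\|_c=\|\jb y^{-\frac74}V\|_{H^{k-1}}$ is compact with respect to that of $\cX$.

\begin{lem}\label{lem:semigroup}
The operator $\cL$ generates a $C_0$-semigroup on the real Hilbert space $\cX$. There are $0<\kappa<\frac14$, $\eta>0$ and an invariant splitting $\cX=\cX_+\oplus\cX_-$, with $\dim\cX_+<\infty$, such that $\|e^{s\cL}|_{\cX_-}\|\lesssim e^{-(\kappa+\eta)s}$. For a suitable inner product on $\cX_+$, with norm $|\cdot|$, we have $\jb{\cL a,a}\geq(\eta-\kappa)|a|^2$.
\end{lem}

\begin{proof}
By \eqref{eq:comm} and Leibniz' rule, we have for $|\alpha|=k$
\[
\|[\partial^\alpha,M]V\|_{L^2}+\|\jb y^{-\frac32}MV\|_{L^2}+\|\jb y^{\frac32}[D,\jb y^{-3}]V\|_{L^2}\lesssim\|V\|_c .
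\]
Thus $M$ is bounded on $\cX$. Let $\jb yV\in H^\infty$. The contribution of $-\Lambda$ to $\Re\jb{\cL V,V}_\cX$ is
\[
-\tfrac12\|\jb y^{-\frac32}V\|_{L^2}^2+\tfrac32\|\jb y^{-\frac52}V\|_{L^2}^2-(k-1)\|\nabla^kV\|_{L^2}^2 .
\]
By the choice of $k$ it follows that
\[
\Re\jb{\cL V,V}_\cX\leq-\tfrac14\|V\|_\cX^2+C\|V\|_c^2=-\tfrac14\|V\|_\cX^2+\jb{\mathcal KV,V}_\cX
\]
with a compact operator $\mathcal K$. The same holds for $\cL-M$. The explicit semigroup of $\cL-M$ preserves $\jb y^{-1}H^\infty$. So it extends to $\cX$, with this space as a core. Hence $\cL$ is a generator, and $\|e^{s(\cL-\mathcal K)}\|\leq e^{-s/4}$.

The essential growth bound of a semigroup is unchanged by compact perturbations of its generator, so that of $e^{s\cL}$ is at most $-\frac14$. Consequently the spectrum of the complexification of $\cL$ in $\{\Re\geq-\frac15\}$ consists of finitely many eigenvalues of finite multiplicity. On the complement of their spectral subspace the semigroup is $O(e^{-s/5})$. See \cite[IV.2, V.3]{EN} for these facts. Choose $\kappa\in(0,\frac15)$ so that no eigenvalue has real part $-\kappa$, and let $\cX_+$ correspond to the eigenvalues with larger real part.
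\end{proof}

For $\|V\|_{L^\infty}+\|V\|_\cX\lesssim1$ we have the nonlinear estimate
\begin{equation}\label{eq:N}
\|\mathcal N(V)\|_\cX\lesssim\|V\|_{C^2}\|V\|_\cX\lesssim\big(\|V\|_{L^\infty}+\|V\|_\cX\big)\|V\|_\cX .
\end{equation}
For $T(V)$ this follows from \eqref{eq:tame} and the pointwise bound $|T(V)|\lesssim\|V\|_{C^1}^2\,\min(|y|^{-1},|y|^{-3})*|V|$. The other terms of $\mathcal N(V)$ are
\[
M_0\cdot\big(\Sigma(V)-Q-\Re(\bar VN)\big)+(VM_1+V^2M_2)\cdot(\Sigma(V)-Q)+V^2M_2\cdot Q .
\]
For these we use $\|VV'\|_\cX\lesssim\|V\|_{L^\infty}\|V'\|_\cX+\|V'\|_{L^\infty}\|V\|_\cX$, the boundedness of $M_j$ on $\cX$, which follows from \eqref{eq:comm}, and the kernel bound
\begin{equation}\label{eq:Msup}
|M_j\cdot G(y)|\lesssim\jb y^{-\frac12}\|G\|_{C^1}.
\end{equation}

\subsection{The exterior region}

\begin{lem}\label{lem:exterior}
Let $\kappa'=\frac\kappa{2k}$ and let $\lambda_0$ be small. Suppose that $v(-\lambda_0)$ is smooth, supported in $|\varpi|\leq\frac1{400}$, and $O(\lambda_0^\kappa)$ in $L^\infty$. Suppose that on an interval $[-\lambda_0,t_1]$, $t_1<0$, the solution of \eqref{eq:v} satisfies
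\[
\|V\|_\cX\leq\lambda^{\kappa/2},\qquad\|v\|_{L^\infty}+\|v\|_{H^k(|\varpi|>\frac1{200})}\leq1 .
\]
Then on this interval, with constants independent of $\lambda_0$ and $t_1$,
\[
\|\lambda\mathcal E(t,\lambda\,\cdot)\|_\cX\lesssim\lambda^{\frac34},\qquad\|v\|_{L^\infty}+\|v\|_{H^k(|\varpi|>\frac1{200})}\lesssim\lambda_0^{\kappa'}.
\]
\end{lem}

\begin{proof}
The Gagliardo-Nirenberg inequality gives $\|\nabla^2V\|_{L^\infty}\lesssim\|\nabla^kV\|_{L^2}^{2/(k-1)}$. Hence
\begin{equation}\label{eq:star}
|v|_*+|\tilde v|_*\lesssim\lambda^{\kappa'-1},\qquad\|v\|_{H^k(\R^n)}\lesssim\lambda^{-k}.
\end{equation}

{\it (i): The source.} On the disc $|\varpi|<\frac1{20}$ we have $\tilde u=u$, and so $\mathcal E=i\ell\cdot(D_{\R^n}u-D_{\R^2}\tilde u)$. On this disc $\tilde u$ and $\ell$ are $O(1)$ in $L^\infty$, $O(\lambda^{-\frac14})$ in $C^{\frac14}$, and $O(\lambda^{1-k})$ in $H^k$. By \eqref{eq:order0} and pseudolocality, on $|\varpi|<\frac1{50}$ we get
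\[
\|\mathcal E\|_{L^\infty}\lesssim\lambda^{-\frac14},\qquad\|\mathcal E\|_{H^k}\lesssim\lambda^{\frac34-k}.
\]
On $|\varpi|>\frac1{100}$ we write $\mathcal E$ as $\chi_{1/20}$ times the right hand side of \eqref{eq:v}, minus the corresponding planar expression in $\tilde v$. The terms of order one cancel by \eqref{eq:order0}. The remaining terms are bounded in $H^k$, by the hypothesis, Lemma~\ref{lem:Gamma} and pseudolocality. For $|\varpi|\geq\frac15$ they are $O(|\varpi|^{-3})$ with all derivatives, because $U$ is an exact solution and $\tilde u-U$ is supported in $|\varpi|\leq\frac1{10}$. Rescaling gives the bound for $\mathcal E$.

{\it (ii): The exterior norm.} Let $\frac1{400}\leq\rho<\rho'\leq\frac1{200}$, and put $\mathsf y_\rho(t)=\|v(t)\|_{H^k(|\varpi|>\rho)}$. Let $\theta$ be a smooth cutoff which is supported in $|\varpi|>\rho$ and equals $1$ on $|\varpi|>\rho'$. Then
\[
(\partial_t-iD)(\theta v)=i[\theta,D]v+i\theta T(v)+\theta B(t,v),\qquad\theta v(-\lambda_0)=0 .
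\]
By \eqref{eq:tame}, \eqref{eq:star} and pseudolocality, the right hand side is $O(\lambda^{\kappa'-1}(1+\mathsf y_\rho))$ in $H^k$. Therefore
\[
\mathsf y_{\rho'}(t)\lesssim_{\rho,\rho'}\int_{-\lambda_0}^t|t'|^{\kappa'-1}\big(1+\mathsf y_\rho(t')\big)\,dt' .
\]
We start from $\mathsf y_{1/400}\lesssim\lambda^{-k}$. Each use of this inequality gains at least $\lambda^{\kappa'/2}$, until we reach $\mathsf y_\rho\lesssim1$ for some $\rho<\frac1{200}$ after a fixed number of steps. One more step gives $\mathsf y_{1/200}\lesssim\lambda_0^{\kappa'}$.

{\it (iii): The supremum.} The sum $\sum_jV^jM_j\cdot\Sigma(V)$ is $O(\jb y^{-\frac12})$ by \eqref{eq:Msup}. It is also $O(\lambda^{\kappa/2})$ in $\cX$, hence $O(\jb y^{\frac32}\lambda^{\kappa/2})$ pointwise. So it is $O(\lambda^{\kappa/8})$. With \eqref{eq:star} and (i), the planar equation gives $\|\tilde v_t\|_{L^\infty}\lesssim\lambda^{\kappa'-1}$. We integrate this in time, and use (ii) where $v\neq\tilde v$.
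\end{proof}

\subsection{Choice of the data}
Let $\pi_\pm$ be the projections onto $\cX_\pm$. Since $C_c^\infty$ is dense in $\cX$, there is a linear map $\iota:\cX_+\to C_c^\infty$ with $\pi_+\iota=\mathrm{id}$. For $a$ in the closed unit ball of $\cX_+$ we solve \eqref{eq:v} with
\[
v(-\lambda_0,x)=e^{i\Omega s_0}\lambda_0^\kappa\,(\iota a)\big(\varpi(x)/\lambda_0\big),\qquad s_0=-\log\lambda_0 .
\]
Thus $V(s_0)=\lambda_0^\kappa\,\iota a$. We follow the solution as long as
\begin{equation}\label{eq:boot}
|\pi_+V|\leq\lambda^\kappa,\qquad\|\pi_-V\|_\cX\leq A\lambda^\kappa,\qquad\|v\|_{L^\infty}+\|v\|_{H^k(|\varpi|>\frac1{200})}\leq c .
\end{equation}
Here we choose first $A$ large, then $c$ small, and then $\lambda_0$ small. While \eqref{eq:boot} holds, the $H^k$ norm of $v$ stays finite, and Lemma~\ref{lem:exterior} applies. It shows that the third inequality is strict. With \eqref{eq:N}, it also bounds the two forcing terms in the equation for $V$ by
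\[
C(c+\lambda^{\kappa/2})A\lambda^\kappa+C\lambda^{\frac34}\leq c'\lambda^\kappa
\]
in $\cX$, where $c'$ is as small as we please. By Lemma~\ref{lem:semigroup} and Duhamel's formula, $\|\pi_-V\|_\cX\leq C\lambda^\kappa$ with $C$ independent of $A$. So the second inequality is strict as well. Finally, $a(s)=\lambda^{-\kappa}\pi_+V$ satisfies
\[
\frac12\frac d{ds}|a(s)|^2\geq\eta|a(s)|^2-Cc'|a(s)|>0\qquad\text{when }|a(s)|=1 .
\]
Thus a solution can leave the region \eqref{eq:boot} only through $|a(s)|=1$, and it does so transversally. Suppose that this happens for every initial value $a$. Then the exit time is continuous in $a$, and equals $s_0$ when $|a|=1$. The exit point then defines a retraction of the unit ball of $\cX_+$ onto its boundary, contradicting Brouwer's theorem. (If $\cX_+=\{0\}$, no exit is possible at all.)

Hence, for some $a$, the bounds \eqref{eq:boot} hold on all of $[-\lambda_0,0)$. The corresponding half-wave map lies in $e_3+C([-\lambda_0,0);H^\infty)$. Its datum is smooth and equals $e_3$ outside of a compact set. It is the only solution in this class with that datum, since the difference $w$ of two solutions satisfies
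\[
\frac d{dt}\|w\|_{L^2}^2=\jb{[u\times,D]w,w}\lesssim|u|_*\|w\|_{L^2}^2 .
\]
The bounds \eqref{eq:boot} give $\|\nabla u(t)\|_{L^\infty}\lesssim\lambda^{-1}$, and they show that $V\to0$ in $C^1_{loc}$. This is \eqref{eq:conv}. As $Q$ is not constant, we get $\|\nabla u(t)\|_{L^\infty}\gtrsim\lambda^{-1}$. Translating time by $T=\lambda_0$ completes the proof of Theorem~\ref{thm:Main}.\qed

\end{document}
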